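\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\tC}{\widetilde C}
\newcommand{\hF}{\widehat F}
\newcommand{\hp}{\widehat\phi}
\newcommand{\bp}{\bar\phi}

\begin{document}

\title{Mapping Class Groups of Severi Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the topological monodromy of the Severi variety of irreducible
complex plane curves of degree $d$ with $\delta\geq1$ nodes and geometric genus
$g\geq5$. It is the stabilizer, in the mapping class group of the nodal curve, of
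the $(d-3)$-spin structure given by adjunction. We deduce that the monodromy of
the normalizations is the whole mapping class group of genus $g$, and we decide
which nonseparating simple closed curves on a nodal plane curve are vanishing
cycles.
\end{abstract}

\section{Introduction}

Every family of algebraic curves carries a topological invariant, its monodromy
group, which consists of the mapping classes obtained by transporting one fibre
around loops in the base. This group decides whether the family stays irreducible
when level structures or markings are added, and it governs which loops on a
fibre can be pinched in a degeneration. The simplest case is the family of smooth
plane cubics, whose monodromy group is all of $SL_2(\ZZ)$. In higher degree the
adjunction formula imposes a constraint, since $\mathcal O(1)$ is a $(d-3)$-rd
root of the canonical bundle of a plane curve of degree $d$.

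\medskip

This paper concerns the Severi variety $V_{d,g}$ of irreducible plane curves of
degree $d$ and geometric genus $g$ with only nodes as singularities. It is
smooth, and it is irreducible by a theorem of Harris \cite{Ha}. We write
\[
\delta=\binom{d-1}{2}-g,\qquad r=d-3,
\]
and we always assume that the number of nodes $\delta$ is positive. For
$C\in V_{d,g}$ let $\tC$ be the normalization and $P\subset\tC$ the set of the
$2\delta$ points over the nodes. The mapping class group $\Mod(C)$ consists of
the orientation preserving mapping classes of $(\tC,P)$ that respect the division
of $P$ into pairs. The universal curve defines a monodromy map
\[
\mu:\ \pi_1(V_{d,g},C)\longrightarrow\Mod(C).
\]
Its image preserves the $r$-spin structure $\hp$ coming from
$\omega_C\cong\mathcal O_C(r)$ (see Sect.~\ref{sect-mon}). In
Sect.~\ref{sect-main} we prove that there is no other constraint.

\begin{main}\label{A}
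If $g\geq5$, the image of $\mu$ is the stabilizer $\Mod(C)[\hp]$. Its index in
$\Mod(C)$ is $r^{2g+\delta}/\gcd(2,r)$.
\end{main}

One may also forget $P$ and keep only the normalization. A single node is enough
to remove the constraint altogether.

\begin{main}\label{B}
For all $g\geq2$ and $\delta\geq1$, the monodromy map
$\pi_1(V_{d,g},C)\to\Mod(\tC)$ is surjective.
\end{main}

Equivalently, the space of curves in $V_{d,g}$ with a Teichm\"uller marking of
the normalization is connected. Harris' irreducibility theorem thus persists
after pull-back to any connected unramified cover of the moduli stack
$\mathcal M_g$.

\medskip

Our last result concerns vanishing cycles. Donaldson \cite{Do} asked which simple
closed curves can be contracted when a curve moving on an algebraic surface
acquires a node. For \emph{smooth} curves in a complete linear system, this
question and the monodromy problem are well understood. Beauville \cite{Be}
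computed the homological monodromy of smooth plane curves. The topological
problem on toric surfaces, the plane included, was solved in the work of
Cr\'etois and Lang \cite{CL}, Salter \cite{Sa}, and Calderon and Salter
\cite{CS21}. Banerjee and Salter treated complete intersections \cite{BS24} and
sufficiently ample systems on simply connected surfaces \cite{BS25}.

A Severi variety is not a linear system, and for large $\delta$ it does not help
to blow up the nodes, since a general curve is then determined by them. As far as
we know, the study of its monodromy has been confined to the finite permutation
groups induced on the nodes \cite{Ha,La} and on their preimages \cite{Sy}.
Theorem~\ref{A} gives the whole group, for any number of nodes, and it answers
Donaldson's question for nonseparating curves on nodal plane curves.

\begin{main}\label{C}
Let $g\geq5$ and $1\leq k\leq g-2$. Let $c_1,\dots,c_k$ be disjoint simple closed
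curves in $\tC\setminus P$ whose union is nonseparating. They are the vanishing
cycles of a degeneration of $C$, inside $V_{d,g}$, to a curve of $V_{d,g-k}$ if
and only if $\hp(c_i)=0$ in $\ZZ/r$ for all $i$.
\end{main}

The proof starts from Severi's degeneration to a union of lines. As in
\cite{PS,BS24,BS25}, we then apply the generation theorem of Calderon and Salter
\cite{CS23} for framed mapping class groups. The new work is to find enough
vanishing cycles while all $\delta$ nodes are kept, and to separate the points of
$P$ from each other by such cycles. Everything we need comes from deforming three
of the lines at a time. The hypothesis $g\geq5$ is that of the generation
theorem; we do not decide whether Theorems~\ref{A} and~\ref{C} hold in smaller
genus.

\subsection{Winding numbers}\label{sect-wind}

Let $S$ be a compact connected oriented surface, $UTS$ its unit tangent bundle
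and $\Mod(S)$ its mapping class group relative to $\partial S$. A \emph{framing},
respectively an \emph{$r$-spin structure}, is a class $\phi\in H^1(UTS;R)$ with
value $1$ on a fibre, where $R=\ZZ$, respectively $R=\ZZ/r$. A nowhere vanishing
vector field defines a framing. A vector field with isolated singularities of
index divisible by $r$ defines an $r$-spin structure.

The \emph{winding number} $\phi(c)$ of an oriented simple closed curve is the
value of $\phi$ on its tangent lift. Write $T_c$ for the Dehn twist, with signs
chosen so that $[T_c(x)]=[x]+\langle x,c\rangle[c]$. By \cite{HJ},
\begin{equation}\label{HJ}
\phi(T_c(x))=\phi(x)+\langle x,c\rangle\,\phi(c),\qquad
\sum_{c\subset\partial S'}\phi(c)=\chi(S'),
\end{equation}
where $S'$ is any subsurface and $\partial S'$ has the boundary orientation.

For $f\in\Mod(S)$ define $\theta(f)\in H_1(S;R)$ by
$\langle x,\theta(f)\rangle=\phi(\tilde x-f_*^{-1}\tilde x)$, where $x$ is a
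cycle relative to $\partial S$ and $\tilde x$ is a lift to $UTS$. Then (cf.\
\cite[Sect.~2]{RW})
\begin{equation}\label{theta}
\theta(fh)=\theta(f)+f_*\theta(h),\qquad \theta(T_c)=\phi(c)[c].
\end{equation}
Since Dehn twists generate $\Mod(S)$, these formulas show that $\theta$ is
compatible with inclusions of surfaces and with reduction of coefficients. We put
$\Mod(S)[\phi]=\theta^{-1}(0)$. This is the stabilizer of the structure
\emph{relative to the boundary}, that is, up to homotopies which are constant on
$\partial S$. The relative structures with given boundary values form a torsor
under $H_1(S;R)$.

We use two further results. By Johnson \cite{Jo}, a $2$-spin structure on a
closed surface defines a quadratic form $q$ on $H_1(S;\ZZ/2)$ with
$q([c])=\phi(c)+1$ for simple closed $c$. As for any quadratic form,
\begin{equation}\label{arf}
\Arf\big(q+\langle\,\cdot\,,v\rangle\big)=\Arf(q)+q(v).
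\end{equation}

\begin{thm}[{\cite[Thm.~2.9]{RW}}]\label{RW}
Let $S$ have genus at least $2$ and nonempty boundary. If the set of relative
$r$-spin structures with given boundary values is not empty, it consists of
exactly $\gcd(2,r)$ orbits of $\Mod(S)$.
\end{thm}

\subsection{The boundary of the Severi variety}\label{sect-boundary}

Let $D$ be a reduced, possibly reducible, nodal plane curve of degree $d$.
Suppose that $\delta$ of its nodes are \emph{assigned}, and that $D$ stays
connected when these are normalized. It is classical that the nodes of $D$ can be
smoothed independently (see \cite{Ha}). More precisely, the small deformations of
$D$ in which the assigned nodes persist form a manifold, and the smoothing
parameters $\tau_e$ of the unassigned nodes are part of a coordinate system on
it.

The locus where all $\tau_e\neq0$ is a connected open subset of $V_{d,g}$. We
call its members \emph{near} $D$. If $C$ is near $D$, then $\tC$ arises from the
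normalization of $D$ by replacing the two discs at each unassigned node by an
annulus. We call the core of this annulus a \emph{neck}. The local description
has the following consequences.

\begin{enumerate}
\item[(N1)] A small loop around $\tau_e=0$ has as monodromy the Dehn twist about
the corresponding neck.
\item[(N2)] A path $D_s$ of such curves, with a constant number of nodes, can be
followed by a path in $V_{d,g}$ of curves near $D_s$. The transport along the
latter is induced by the transport of the normalizations of the $D_s$ with their
special points, up to twists about necks. If $D_s$ is a loop preserving the set
of assigned nodes, it can be followed by a loop.
\item[(N3)] If $D'$ is a small deformation of $D$ smoothing only some of the
unassigned nodes, then curves near $D'$ are near $D$.
\end{enumerate}

In Theorem~\ref{C}, a degeneration means a path in $V_{d,g}$ from $C$ to a curve
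near some $D\in V_{d,g-k}$. Its vanishing cycles are the $k$ necks, transported
back to $C$.

\section{The monodromy map}\label{sect-mon}

In this section we describe the invariant spin structure and compute the index of
its stabilizer. From now on $G\subset\Mod(C)$ is the image of $\mu$.

Let $F$ be the complement in $\tC$ of small open discs around the points of $P$.
Joining the paired boundary circles of $F$ by annuli gives a closed surface $\hF$
of genus $g+\delta$. We identify $\hF$ with a smooth plane curve close to $C$.
The cores $n_1,\dots,n_\delta$ of the annuli are then the vanishing cycles of the
nodes of $C$. An element of $\Mod(C)$ induces a mapping class of $\hF$, which is
well defined up to twists about the $n_i$.

Choose a line at infinity $\ell$ transversal to $C$, and let $Q\subset F$ be the
set of the $d$ points on it. If $f(x,y)=0$ is the affine equation of $C$, the
form
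\[
\omega=dx/f_y
\]
on $\tC$ has simple poles at $P$, zeros of order $r$ at $Q$, and no other zeros
or poles. Its dual vector field defines a framing $\phi$ of $F\setminus Q$. A
small positive circle around a point where $\omega$ has order $m$ has winding
number $m+1$. Thus $\phi$ vanishes on the boundary circles of $F$, and its
reduction modulo $r$ extends to an $r$-spin structure $\bp$ on $F$.

The same construction on the nearby smooth curve extends $\bp$ to an $r$-spin
structure $\hp$ on $\hF$. This is the structure defined by the root
$\mathcal O(1)$ of the canonical bundle, so it is independent of $\ell$ and
invariant under the monodromy of smooth plane curves (cf.\ \cite{Sa}).

On the annulus $zw=\tau$ replacing a node, $\omega$ is close to a nonzero
multiple of $dz/z$. Hence vanishing cycles have winding number zero. In
particular the twists about the $n_i$ preserve $\hp$, so the stabilizer
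$\Mod(C)[\hp]$ is well defined.

\begin{prop}\label{upper}
We have $G\subset\Mod(C)[\hp]$. If $g\geq2$, the latter group has index
$r^{2g+\delta}/\gcd(2,r)$ in $\Mod(C)$.
\end{prop}

\begin{proof}
A loop in $V_{d,g}$ can be followed by a loop of smooth curves, as in (N2) with
no node assigned. The monodromy of that loop preserves $\hp$. This proves the
inclusion.

Since $F$ is connected, the classes $[n_i]$ are part of a basis of
$H_1(\hF;\ZZ)$. So there are $r^{2g+\delta}$ $r$-spin structures on $\hF$ which
vanish on all $n_i$. They are all obtained by gluing from relative structures on
$F$ with the boundary values of $\bp$. By Thm.~\ref{RW} they form at most
$\gcd(2,r)$ orbits of $\Mod(C)$. If $r$ is even, then $q([n_1])=1$, so by
(\ref{arf}) translation by $[n_1]$ changes the Arf invariant of the reduction
modulo $2$. In that case there are two orbits, and they have the same size.
\end{proof}

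\begin{defi}
A simple closed curve $c\subset F\setminus Q$ is \emph{good} if $\phi(c)=0$ and
$T_c\in G$.
\end{defi}

Transport along a path in $V_{d,g}$ of curves transversal to $\ell$ preserves
both $G$ and $\phi$. So the vanishing cycle of a degeneration which stays
transversal to $\ell$ is good. By (\ref{HJ}), the twist about a good curve and
its inverse take good curves to good curves.

\section{Line arrangements, cubics and their vanishing cycles}\label{sect-main}

This section is devoted to the following statement, which together with
Prop.~\ref{upper} gives Theorem~\ref{A}.

\begin{thm}\label{lower}
If $g\geq5$, then $\Mod(C)[\hp]\subset G$.
\end{thm}

Since $V_{d,g}$ is connected, we are free to choose $C$. We take it near a union
of $d$ lines, so that $F$ is described by a graph. Deformations of three lines
give good curves, and also products of two half twists which exchange two nodes.
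With the good curves we fill a subsurface of genus $g$ that reaches the two
points over one node. The half twists then carry good curves to all the other
nodes. In the end only some discs around points of $Q$ are left over, and these
are dealt with in Appendix~A.

\subsection{A model near a union of lines}\label{sect-model}

For distinct $a_1,\dots,a_d\in\CC$ consider the lines
\[
L_i=\{(a_i+t,\ a_it)\ :\ t\in\CC\}.
\]
No two are parallel and no three are concurrent. In the coordinate $t$ on $L_i$,
the point $L_i\cap L_j$ is $t=a_j$.

Let $\Gamma$ be a connected graph on the vertices $1,\dots,d$, with $d-1+g$ edges
and without loops or multiple edges. It has exactly $\delta$ \emph{non-edges},
that is, pairs of vertices which are not joined. We assign the nodes
$L_i\cap L_j$ which correspond to the non-edges and take $C$ near $\bigcup L_i$.

Then $\tC$ consists of $d$ copies of the $t$-sphere, which we call \emph{sheets}.
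For an edge $ij$, the sheets $i$ and $j$ are joined through a neck $e_{ij}$,
which is a good curve. For a non-edge $ij$, the point $a_j$ of sheet $i$ is a
point $p_{ij}\in P$, paired with $p_{ji}$. We denote by $b_{ij}$ the boundary
circle of $F$ around $p_{ij}$. Each sheet contains one point $\infty_i$ of $Q$.

We now take $a_j=\exp(2\pi\sqrt{-1}\,j/d)$ and call the straight arcs $[0,a_j]$
\emph{spokes}. Let $v_i$ be the origin of sheet $i$. For an edge $ij$, the spoke
to $a_j$ in sheet $i$ and the spoke to $a_i$ in sheet $j$ join up to a
\emph{segment} $s_{ij}$ from $v_i$ to $v_j$, which crosses $e_{ij}$ once. For a
non-edge $ij$, the spoke to $a_j$ in sheet $i$ is a \emph{leg} from $v_i$ to
$b_{ij}$. Let $X\subset F$ be the graph formed by all segments, necks, legs and
circles $b_{ij}$. Its complement consists of $d$ open discs, one around each
$\infty_i$.

For a triple $I=\{i,j,k\}$ let $\Delta_I\subset\CC$ be a thin disc neighbourhood
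of the three corresponding spokes. Let $W_I\subset\tC$ be the union of the copies
of $\Delta_I$ in the sheets $i,j,k$, joined through the necks between these
sheets. If $\gamma$ is an arc between two points of $P$, we write
$\sigma_\gamma$ for the half twist along it.

\subsection{Deforming three lines}

\begin{prop}\label{cubic}
Let $I=\{i,j,k\}$ be a triple of vertices.
\begin{enumerate}
\item[(a)] If $ij$, $jk$ and $ik$ are edges, the triangle
$t_{ijk}=s_{ij}\cup s_{jk}\cup s_{ik}$ is good.
\item[(b)] Suppose that $ij$ and $jk$ are edges and $ik$ is not, so that $W_I$ is
a sphere with three boundary circles and two marked points $p_{ik},p_{ki}$. Then
every simple closed curve in $W_I$ which separates one boundary circle and one
marked point from the rest is good. Moreover $G$ contains a half twist exchanging
$p_{ik}$ and $p_{ki}$.
\item[(c)] Suppose that $ij$ is an edge, and $ik$ and $jk$ are not. Let $\alpha$
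be the arc from $p_{ki}$ to $p_{kj}$ along two legs. Let $\beta$ be the arc from
$p_{ik}$ to $p_{jk}$ along a leg, the segment $s_{ij}$ and another leg. Then
$\sigma_\alpha\sigma_\beta\in G$.
\end{enumerate}
\end{prop}

\begin{proof}
We first reduce to a statement on cubics. Move the points $a_m$ by an isotopy of
$\CC$, so that $a_i,a_j,a_k$ become $-1,0,1$ and $\Delta_I$ becomes a round disc
about the origin. By (N2) it suffices to argue in the new position. The lines
$L_i,L_j,L_k$ now bound a real triangle. In each of the three sheets, $\Delta_I$
contains only two special points, and an arc joining them in $\Delta_I$ is unique
up to isotopy. So $t_{ijk}$, $\alpha$ and $\beta$ follow the sides of the real
triangle, up to twists about necks. Such twists do not affect the claims, because
necks are good.

Let $f_0$ be the product of the equations of the three lines. Let $\mathcal A$ be
the affine space of cubic polynomials with the same terms of degree three as
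$f_0$, and let $K\subset\mathcal A$ be any compact convex set containing $f_0$.
The cubics of $K$ cross $\ell$ transversally at three fixed points. So there is a
ball $B\subset\CC^2$ outside of which each of them consists of three smooth
discs, transversal to $\partial B$.

Next multiply all $a_m$ with $m\notin I$ by a large real number. The lines $L_m$
tend to $\ell$. Their mutual intersections $(a_m+a_n,\,a_ma_n)$ tend to the point
at infinity of the $y$-axis, which lies on none of our cubics. Eventually,
therefore, these lines miss $B$, and their union with any cubic of $K$ has only
nodes outside $B$. The part outside $B$ is a topologically trivial family, since
$K$ is contractible. The part inside $B$ corresponds to $W_I$.

Smooth the unassigned nodes of $f_0$ slightly, and consider an equisingular loop
in $\mathcal A$ based at the resulting cubic. We may assume that it lies in $K$.
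By (N1)--(N3) its monodromy on $W_I$, extended by the identity, belongs to $G$.
In the same way, the vanishing cycle of a nodal degeneration in $\mathcal A$
which keeps the assigned nodes is good. It remains to exhibit such loops and
degenerations. We use affine coordinates in which $f_0$ is a multiple of
$xy(1-x-y)$ and $L_i,L_j$ are the axes.

(a) For $0<s<1/27$ the cubic $xy(1-x-y)=s$ is smooth and has a real oval inside
the triangle. For small $s$ the oval follows the three sides. As $s\to1/27$ it
shrinks to a nondegenerate critical point. So it is a vanishing cycle.

(b) Let $\mathcal N$ be the space of irreducible nodal cubics in $\mathcal A$,
with an ordering of the two branches at the node. The normalization, with the
three points at infinity $z_1,z_2,z_3$ and the two points $p,p'$ over the node,
defines a map $\mathcal N\to\mathcal M_{0,5}$. Conversely, given five distinct
points on $\PP^1$, identify $p$ with $p'$ and embed the result by
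$|z_1+z_2+z_3|$. Affine coordinates in which $z_1,z_2,z_3$ are the prescribed
points of $\ell$ exist, and they are unique up to translations and homotheties.
So $\mathcal N\to\mathcal M_{0,5}$ is a principal bundle with connected structure
group.

It follows that $\mathcal N$ is connected, and that $\pi_1(\mathcal N)$ maps onto
the pure mapping class group of the sphere with five marked points. This group is
transitive on the simple closed curves which separate a given pair of points from
the other three. Hence it suffices to find one vanishing cycle for each pair
$\{z_m,p\}$ and $\{z_m,p'\}$. To do so, take the line of $f_0=0$ through $z_m$,
keep one of the nodes on it, and smooth the two other nodes of $f_0$. The neck on
that line separates $z_m$ and one branch of the node from the other three points.
Both orderings of the branches give points of $\mathcal N$, so all six pairs
occur.

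Finally, $\mathcal A$ contains a cuspidal cubic and induces a versal deformation
of its cusp. The nearby nodal curves are locally $w^2=(z-s)^2(z+2s)$. In the
parameter $u$ with $u^2=z+2s$, the points over the node are $u=\pm\sqrt{3s}$. A
loop of $s$ around $0$ gives a half twist exchanging them. As $\mathcal N$ is
connected, this loop can be joined to our base point.

(c) Consider the cubics $(xy-s)(1-x-y)=0$. The function $x$ is a coordinate on
both the conic and the line, and on both of them the two nodes are the roots of
$x(1-x)=s$. Let $s$ move along the real axis from a small positive value to a
value close to $1/4$, turn once around $1/4$, and return. On each component the
monodromy is the half twist along the real interval between the two roots. For
small $s$, the interval on the line follows the side of the triangle on $L_k$,
and the interval on the conic follows the two other sides. These are $\alpha$ and
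$\beta$.
\end{proof}

\subsection{An input from Calderon and Salter}

We recall the generation theorem in the form in which we need it. An
\emph{assemblage} on a surface $S$ is a sequence of simple closed curves
$c_1,\dots,c_N$ with the following properties.

\begin{enumerate}
\item The curves $c_1,\dots,c_{10}$ meet pairwise in at most one point,
transversally. Their intersection graph is a tree containing the Dynkin diagram
$E_6$. A regular neighbourhood $S_{10}$ of their union has genus $5$.
\item For $n>10$, the curve $c_n$ meets $S_{n-1}$ in a single arc. It is
nonseparating in a regular neighbourhood $S_n$ of $S_{n-1}\cup c_n$.
\item $S_N=S$, up to isotopy.
\end{enumerate}

\begin{thm}[{\cite[Thm.~B]{CS23}}]\label{CS}
Let $\phi$ be any framing of $S$, and let $c_1,\dots,c_N$ be an assemblage on $S$
with $\phi(c_n)=0$ for all $n$. Then the twists $T_{c_n}$ generate
$\Mod(S)[\phi]$.
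\end{thm}

For a connected subgraph $Y\subset X$ let $N(Y)$ be a regular neighbourhood in
$F$. We say that $Y$ is \emph{assembled} if $N(Y)$ carries an assemblage of good
curves. In that case $G$ contains the image of $\Mod(N(Y))[\phi]$. In particular,
every simple closed curve of winding number zero in $N(Y)$ is good.

We enlarge assembled graphs by the following rule, which restates the second
condition above.

\begin{enumerate}
\item[($*$)] Let $Y\subset Y'$, where $Y$ is assembled and $N(Y')$ is obtained
from $N(Y)$ by attaching one $1$-handle. If a good nonseparating curve of $N(Y')$
runs exactly once over this handle, then $Y'$ is assembled.
\end{enumerate}

\subsection{The choice of the graph}

If $\delta=1$, let $\Gamma$ be the complete graph with the edge $13$ removed.
Otherwise choose $6\leq m\leq d$ and a set $J$ with
$1\in J\subset\{1,\dots,m-1\}\setminus\{3\}$, and give $\Gamma$ the following
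edges:
\begin{itemize}
\item all pairs in $\{1,\dots,m-1\}$ except $13$;
\item the pairs $jm$ with $j\in J$;
\item the pairs $\{n-1,n\}$ with $m<n\leq d$.
\end{itemize}
The first Betti number of this graph is $\binom{m-2}{2}+|J|-2$. For fixed $m$ it
takes all values from $\binom{m-2}{2}-1$ to $\binom{m-1}{2}-2$. So we can make it
equal to any given $g$ with $5\leq g\leq\binom{d-1}{2}-2$.

The bridges of $\Gamma$, that is its separating edges, are the edges of the third
kind, together with $1m$ if $J=\{1\}$. Note that the vertex $2$ lies on no
bridge. Call two non-edges $ik$ and $jk$ \emph{adjacent} if $ij$ is an edge. This
is the situation of Prop.~\ref{cubic}(c).

\begin{lemma}\label{connected}
Any two non-edges of $\Gamma$ are joined by a chain of adjacent non-edges.
\end{lemma}

\begin{proof}
We may assume $\delta>1$. The non-edge $13$ is adjacent to $3m$, because $1m$ is
an edge. Every other non-edge $im$ with $i<m$ is adjacent to $3m$, because
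$i\neq1$. For $n>m$, the non-edge $\{3,n\}$ is adjacent to $\{3,n-1\}$. Finally,
for fixed $n>m$ the non-edges $in$ with $i\leq n-2$ are all joined to each other,
because $\{1,\dots,n-2\}$ spans a connected subgraph.
\end{proof}

\subsection{Assembling the surface}

\begin{lemma}\label{core}
Let $Y_0$ be the union of the nine segments $s_{ij}$ with $i,j\leq5$ and the five
necks $e_{12},e_{14},e_{23},e_{24},e_{45}$. Then $Y_0$ is assembled.
\end{lemma}

\begin{proof}
At every vertex $v_i$ the segments leave in the cyclic order of the points $a_j$
on the unit circle. This determines how triangles cross. Two triangles $t_{ijk}$
and $t_{ijl}$ cross once, along $s_{ij}$, if $a_k$ and $a_l$ lie on the same side
of the chord $a_ia_j$. Otherwise they can be pushed apart. Two triangles
$t_{ijk}$ and $t_{ilm}$ with a single common vertex cross if and only if the
chords $a_ja_k$ and $a_la_m$ cross.

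We apply this to the five triangles
\[
t_{125},\quad t_{145},\quad t_{345},\quad t_{234},\quad t_{235}.
\]
No segment belongs to more than two of them. Consecutive triangles in the list
cross once, along $s_{15}$, $s_{45}$, $s_{34}$ and $s_{23}$ respectively. The
pairs $(t_{125},t_{235})$ and $(t_{345},t_{235})$ share a segment but do not
cross. The four remaining pairs share only a vertex and do not cross.

Slide the crossing of $t_{145}$ and $t_{345}$ into an annulus around $e_{45}$.
For a suitable sign, the curve $t'_{345}=T_{e_{45}}^{\pm1}(t_{345})$ is then
disjoint from $t_{145}$. In the same way we get
$t'_{235}=T_{e_{23}}^{\pm1}(t_{235})$, disjoint from $t_{234}$. No other crossing
is affected. By Prop.~\ref{cubic}(a) we now have ten good curves in $N(Y_0)$,
with intersection graph
\[
\xymatrix@C=4.5mm@R=5mm{
e_{12}\ar@{-}[r] & t_{125}\ar@{-}[r] & t_{145}\ar@{-}[r]\ar@{-}[d] &
e_{45}\ar@{-}[r] & t'_{345}\ar@{-}[r] & t_{234}\ar@{-}[r]\ar@{-}[d] &
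e_{23}\ar@{-}[r] & t'_{235}\\
 & & e_{14} & & & e_{24} & & }
\]
This is a tree, and the first five vertices of the top row form an $E_6$ with
$e_{14}$. The tree has a unique perfect matching, so the intersection matrix is
unimodular. Hence a regular neighbourhood $S_{10}$ of the ten curves, which has
Euler characteristic $-9$, has genus $5$ and one boundary circle. The Euler
characteristic of $N(Y_0)$ is also $5-9-5=-9$. So $N(Y_0)$ differs from $S_{10}$
only by a collar.
\end{proof}

\begin{lemma}\label{genus}
Let $Y_1$ be the union of the segments and necks of all edges which are not
bridges, the circles $b_{13}$ and $b_{31}$, and the two legs leading to these
circles. Then $Y_1$ is assembled.
\end{lemma}

\begin{proof}
We apply ($*$) repeatedly, starting from $Y_0$. If a segment $s_{ij}$ lies on a
triangle of the graph obtained so far, we can add $e_{ij}$. Indeed, this neck is
good, it runs once over the new handle, and it crosses the triangle once. In this
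way we first add the four missing necks between the sheets $1,\dots,5$.

Next take, in increasing order, the vertices $n\geq6$ which have at least two
smaller neighbours. These neighbours span a connected subgraph of $\Gamma$. List
them as $j_1,j_2,\dots$ so that each one after the first is joined to an earlier
one. Add the arc $s_{j_1n}\cup s_{j_2n}$, and then the segments $s_{j_3n},\dots$
one at a time. Each new arc completes a triangle. This triangle is good by
Prop.~\ref{cubic}(a), and it is nonseparating because it crosses a neck which is
already present exactly once. After each arc we add the necks on it. This
exhausts the edges which are not bridges.

Finally consider $W_{\{1,2,3\}}$. Its boundary circle in sheet $2$ surrounds the
necks $e_{12}$ and $e_{23}$, and can be isotoped into the neighbourhood of the
graph obtained so far. Form its band sum with $b_{13}$, along $s_{12}$ and the
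leg to $b_{13}$. The resulting curve is good by Prop.~\ref{cubic}(b). It runs
once over the handle given by this leg and $b_{13}$. It is nonseparating, since
its intersection number with $t_{125}$ is $\pm1$. So we can add $b_{13}$ and its
leg. The same argument, along $s_{23}$, applies to $b_{31}$.
\end{proof}

We can now reach the remaining nodes.

\begin{prop}\label{all}
Let $Y_2$ be obtained from $X$ by omitting the necks of the bridges. Then $Y_2$
is assembled.
\end{prop}

\begin{proof}
Suppose that $Y$ is assembled, and that it is obtained from $Y_1$ by adding some
segments of bridges and some pairs of circles $b_{ij},b_{ji}$ with their legs.
Suppose also that some pair of circles is missing. By Lemma~\ref{connected} there
are adjacent non-edges $ik$ and $jk$ such that $Y$ contains $b_{ik},b_{ki}$ but
not $b_{jk},b_{kj}$. Let $\alpha,\beta$ be the arcs of Prop.~\ref{cubic}(c), so
that $h=\sigma_\alpha\sigma_\beta\in G$.

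Both arcs leave $Y$ once and do not return to it. For $\alpha$ this is clear. For
$\beta$, observe that if $s_{ij}$ is not in $Y$, then $ij$ is a bridge, and
$v_j\notin Y$ because $Y$ is connected. Let $D_\alpha,D_\beta\subset\tC$ be
disjoint thin disc neighbourhoods of the two arcs, containing the circles at
their ends. Removing them from $N(Y)$ amounts to cutting along two arcs, each of
which joins two different boundary circles. So the remaining surface $S^\circ$ is
connected, of genus $g$.

Take a short arc in $D_\alpha\cap N(Y)$ which starts on $\partial D_\alpha$, goes
around $b_{ki}$ and returns to $\partial D_\alpha$. We claim that it can be
closed up by a nonseparating arc of $S^\circ$ to a simple closed curve $c$ with
$\phi(c)=0$. Choose two disjoint one-holed tori in $S^\circ$. By (\ref{HJ}) and
the Euclidean algorithm, the first contains a nonseparating curve $z$ with
$\phi(z)=0$. Close up our arc so that it avoids the first torus and runs once
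over the handle of the second. Then $c\cup z$ does not separate $S^\circ$. So we
can form in $S^\circ$ the band sum of $c$ with a parallel copy of $z$, with the
band attached to either side of $c$. By (\ref{HJ}) the two choices change
$\phi(c)$ by $+1$ and $-1$. The union of the new curve with $z$ still does not
separate $S^\circ$, so we can repeat the operation until $\phi(c)=0$.

Since $Y$ is assembled, $c$ is good. It is disjoint from $D_\beta$, so
$h(c)=\sigma_\alpha(c)$, and the twist about this curve lies in $G$. The curve
$\sigma_\alpha(c)$ agrees with $c$ outside $D_\alpha$. Inside $D_\alpha$ it
passes beside $b_{ki}$, follows $\alpha$, goes around $b_{kj}$ and returns the
same way. Both $c$ and $\sigma_\alpha(c)$ arise from one curve by pushing it, to
the same side, across a simple pole of $\omega$. So their winding numbers agree,
and $\sigma_\alpha(c)$ is good. It is nonseparating, and it runs exactly once
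over the handle given by the rest of $\alpha$ and $b_{kj}$. By ($*$) we can add
these to $Y$.

The same construction with $\alpha$ and $\beta$ exchanged gives a good curve
disjoint from $D_\alpha$. With it we add the rest of $\beta$ and $b_{jk}$.

By induction we reach an assembled graph which contains all circles $b_{ij}$ and
all legs. Every vertex not in $Y_1$ carries a leg, and the graph is connected. So
it contains all segments, and it is equal to $Y_2$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

Put $S=N(Y_2)$. The complement of $Y_2$ in $F$ arises from the $d$ discs of
$F\setminus X$ by gluing along one open arc for each bridge. The bridges form a
forest, so $F\setminus S$ is a union of discs. In each of them the total order of
$\omega$ is a multiple of $r$. The disc around $\infty_2$ contains no other point
of $Q$, so there the order is exactly $r$. By Prop.~\ref{cap} in the appendix,
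the map $\Mod(S)[\phi]\to\Mod(F)[\bp]$ is surjective. With Prop.~\ref{all} and
Thm.~\ref{CS} we conclude that
\begin{equation}\label{pure}
G\ \text{ contains the image of }\ \Mod(F)[\bp].
\end{equation}

By Prop.~\ref{cubic}(c) and Lemma~\ref{connected}, $G$ induces the full symmetric
group on the nodes. By Prop.~\ref{cubic}(b) it contains a half twist exchanging
the two points over one node. Taking conjugates, we get such a half twist
$\sigma_\nu$ for every node $\nu$. So $G$ induces every permutation of $P$ which
respects the pairs.

Now let $f\in\Mod(C)[\hp]$. After multiplying by an element of $G$, which
preserves $\hp$ by Prop.~\ref{upper}, we may assume that $f$ fixes $P$ pointwise.
Then $f$ lifts to $\tilde f\in\Mod(F)$. Since the extension of $\tilde f$ to
$\hF$ preserves $\hp$, the class $\theta(\tilde f)$ lies in the kernel of
\[
H_1(F;\ZZ/r)\longrightarrow H_1(\hF;\ZZ/r).
\]
This kernel is generated by the classes $u_\nu$, where $u_\nu$ is the sum of the
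two boundary circles of $F$ at the node $\nu$. These classes are fixed by
$\Mod(F)$.

The element $\sigma_\nu^2\in G$ is the twist about a curve $c_\nu$ which bounds a
pair of pants with those two circles. They have winding number $0$, so
(\ref{HJ}) gives $\bp(c_\nu)=\pm1$. Hence $\theta(T_{c_\nu})=\pm u_\nu$. After
multiplying $\tilde f$ by powers of the $T_{c_\nu}$, we have $\theta(\tilde f)=0$
by (\ref{theta}). Then $f\in G$ by (\ref{pure}). \qed

\section{Normalizations and degenerations}

We now deduce the two other theorems of the introduction.

\subsection{Proof of Theorem \ref{B}}

Let $g\geq5$, and let $c\subset F$ be a nonseparating simple closed curve. Its
band sum with a boundary circle of $F$ is isotopic to $c$ in $\tC$. By (\ref{HJ})
the winding number changes by $+1$ or $-1$, according to the side of $c$ to which
the band is attached. So $c$ is isotopic in $\tC$ to a curve $c'\subset F$ with
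$\hp(c')=0$, and $T_{c'}\in G$ by Theorem~\ref{A}. Since twists about
nonseparating curves generate $\Mod(\tC)$, the claim follows.

For $2\leq g\leq4$ the claim follows from classical Brill--Noether theory. As
$\delta\geq1$, the Brill--Noether number $3d-2g-6$ is positive. For a general
curve $Z$ of genus $g$, the variety $G^2_d(Z)$ is therefore smooth and connected
\cite[Ch.~V]{ACGH}, and its general member maps $Z$ birationally onto a nodal
curve of degree $d$ \cite{EH}. So the morphism from $V_{d,g}$ to the stack
$\mathcal M_g$ is dominant. Its general fibre is Zariski open in a
$PGL_3$-bundle over $G^2_d(Z)$, hence connected. Such a morphism is surjective on
fundamental groups, and the orbifold fundamental group of $\mathcal M_g$ is
$\Mod(\tC)$. \qed

\subsection{Proof of Theorem \ref{C}}

The condition is necessary, since vanishing cycles have winding number zero and
transport preserves $\hp$.

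For the converse, note first that there is at least one degeneration to
$V_{d,g-k}$. Indeed, in the model of Sect.~\ref{sect-model} choose $k$ edges
outside a spanning tree of $\Gamma$ and smooth the nodes of all other edges. Let
$e_1,\dots,e_k\subset F$ be the vanishing cycles of this degeneration. By
Theorem~\ref{A} it suffices to find an element of $\Mod(F)[\bp]$ which takes the
$c_i$ to the $e_i$.

Both systems are nonseparating, so there is $f\in\Mod(F)$ with $f(c_i)=e_i$. The
relative structures $f_*\bp$ and $\bp$ both vanish on the $e_i$, so they have
representatives which agree near these curves. Let $F'$ be the surface obtained
by cutting $F$ along the $e_i$. It has genus $g-k\geq2$, and we have obtained two
relative structures on it with the same boundary values.

Gluing maps the $\Mod(F')$-orbits of such structures to the $\Mod(F)$-orbits of
relative structures on $F$. By Thm.~\ref{RW} both sets of orbits have
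$\gcd(2,r)$ elements. If $r$ is even the map is not constant, because translation
by $[e_1]$ changes the Arf invariant on $\hF$. So the map is bijective in all
cases. Our two structures lie in the same $\Mod(F)$-orbit, hence in the same
$\Mod(F')$-orbit. Thus $f'f\in\Mod(F)[\bp]$ for some $f'\in\Mod(F')$, and
$f'f(c_i)=e_i$. \qed

\appendix
\section*{Appendix A: From framings to spin structures}
\setcounter{section}{1}\setcounter{thm}{0}

Here we prove the statement on filling discs which was used for
Theorem~\ref{lower}. Related results for closed surfaces are in
\cite{CS23,BS24}. We need a version in which some boundary circles remain.

\begin{prop}\label{cap}
Let $F$ be a compact surface of genus at least $2$ with nonempty boundary. Let
$S$ be the complement in $F$ of disjoint open discs $D_1,\dots,D_n$ with
positively oriented boundaries $\partial_1,\dots,\partial_n$. Let $\phi$ be a
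framing of $S$ with $\phi(\partial_j)=m_j+1$, where $m_1=r$ and all $m_j$ are
divisible by $r$. Let $\bp$ be the induced $r$-spin structure on $F$. Then
$\Mod(S)[\phi]\to\Mod(F)[\bp]$ is surjective.
\end{prop}

\begin{proof}
Let $\mathcal K$ be the kernel of the surjection $\Mod(S)\to\Mod(F)$. Let
$f\in\Mod(S)$ lift an element of $\Mod(F)[\bp]$, so that the image of $\theta(f)$
in $H_1(F;\ZZ)$ is divisible by $r$. We have to achieve $\theta(f)=0$ by
multiplying $f$ on the left by elements of $\mathcal K$.

Let $c\subset S$ be an oriented nonseparating curve. Choose $c'$ bounding a pair
of pants with $c$ and $\partial_j$, such that $[c']=[c]+[\partial_j]$. By
(\ref{HJ}) we have $\phi(c')=\phi(c)+m_j$. The element
$k_{j,c}=T_{c'}T_c^{-1}$ lies in $\mathcal K$, and by (\ref{theta})
\begin{equation}\label{push}
\theta(k_{j,c})=m_j[c]+(\phi(c)+m_j)[\partial_j].
\end{equation}
The group $\mathcal K$ acts trivially on $H_1(F;\ZZ)$, which is generated by the
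classes of nonseparating curves. Using the elements $k_{1,c}$, we can therefore
arrange that $\theta(f)$ lies in
\[
\Lambda=\ker\big(H_1(S;\ZZ)\to H_1(F;\ZZ)\big)
=\big\langle[\partial_1],\dots,[\partial_n]\big\rangle .
\]

As $\Mod(S)$ fixes $\Lambda$, the set $\theta^{-1}(\Lambda)$ is a subgroup on
which $\theta$ is a homomorphism. Let $\Lambda_0$ be the image of
$\mathcal K\cap\theta^{-1}(\Lambda)$. It contains the following classes.

\begin{enumerate}
\item The classes $2[\partial_j]$. Take homologous nonseparating curves $c_1,c_2$
which together bound a subsurface of genus one. Their winding numbers differ by
$2$, so (\ref{theta}) and (\ref{push}) give
$\theta(k_{j,c_1}^{-1}k_{j,c_2})=\pm2[\partial_j]$.
\item The classes $[\partial_j]$ with $m_j$ even, since
$\theta(T_{\partial_j})=(m_j+1)[\partial_j]$.
\item The classes $[\partial_1]+[\partial_j]$ with $j\neq1$ and $m_j$ odd. In
this case $m_1=r$ is odd too. Take a disc in $F$ containing $D_1$, $D_j$ and no
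other $D_i$. On the twist about its boundary, $\theta$ has the value
$(m_1+m_j+1)([\partial_1]+[\partial_j])$, and the coefficient is odd.
\end{enumerate}

So we can achieve $\theta(f)=0$, except possibly when $r$ is odd and we are left
with $\theta(f)=[\partial_1]$. This case does not occur. Indeed, $S$ is a retract
of its double, so the reduction of $\phi$ modulo $2$ extends to a $2$-spin
structure on the double. Let $q$ be its quadratic form. Then
$q([\partial_1])=r+2=1$ in $\ZZ/2$. The extension of $f$ by the identity would
take $q$ to $q+\langle\,\cdot\,,[\partial_1]\rangle$. By (\ref{arf}) it would
change the Arf invariant, which is impossible for a homeomorphism.
\end{proof}

\end{document}
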